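# Stable exploding solitons of arbitrary size in the two-dimensional complex Ginzburg–Landau equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Exploding solitons of the two-dimensional complex cubic-quintic Ginzburg–Landau equation (2D CCQGLE) are known from simulations. We prove that, for open sets of parameters, the equation has solitons that keep an almost constant shape for most of the time, suddenly widen, collapse, and recover that shape. The widening factor can be arbitrarily large, and the fraction of time taken by the event arbitrarily small. The cycle is exponentially stable under all small perturbations, radial or not. The proof reduces the equation to three slow variables, finds a large Shilnikov loop for them, and controls the radiation by a dispersive estimate.

## I. Introduction

The complex cubic-quintic Ginzburg–Landau equation is a standard model of media in which diffraction and self-focusing compete with gain and loss [1]. Its localized solutions, the dissipative solitons, need not be stationary. An exploding soliton looks stationary for a long time, spreads abruptly, and then reassembles. This behavior was found numerically in one dimension [2] and observed in a laser [3]. Akhmediev and Soto-Crespo [4] proposed that it is organized by a Shilnikov homoclinic orbit.

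In two dimensions, Bérard and Mancas [5] computed stationary, spinning, pulsating and exploding solitons at particular parameter values. Other simulations have charted parameter ranges [6] and the random motion caused by asymmetric explosions [7]. Rigorous results, such as [8, 9], concern structures of fixed shape, while pulsations have been analyzed with trial functions [10]. To our knowledge, no exploding soliton has been proved to exist.

Here we prove that stable ones exist, with no bound on the size of the explosion. We work near the critical nonlinear Schrödinger equation. The slow equations are of the type derived formally by Fibich and Papanicolaou [11] and Fibich and Levy [12], and the high-order profile follows the scheme of Raphaël and Szeftel [13]. The main steps are to prove that the slow equations have large homoclinic loops, to find the sign of a higher-order term that decides stability, and to pass to exact solutions although the damping is much slower than the motion of the soliton.

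## II. 2D CCQGLE

In the notation of [5], the equation is
$$\partial_tA=\epsilon A+(b_1+ic_1)\Delta A-(b_3-ic_3)|A|^2A-(b_5-ic_5)|A|^4A,\qquad \mathbf x\in\mathbb R^2. \tag{2.1}$$
We consider linear loss, spectral filtering, saturated cubic gain and saturated self-focusing:
$$\epsilon,\ b_3,\ c_5<0,\qquad b_1,\ c_1,\ c_3,\ b_5>0. \tag{2.2}$$
Let $Q(r)$, $r=|\mathbf x|$, be the Townes profile, the positive decaying radial solution of $\Delta Q-Q+Q^3=0$.

**Theorem.** *Let $R>1$ and $0<\delta<1$. For a nonempty open set of parameters in $\mathbb R^7$ satisfying (2.2), equation (2.1) has a radial solution $A_*\in C(\mathbb R;H^2)$ with $A_*(t+T)=e^{i\Gamma}A_*(t)$ for some $T>0$ and $\Gamma\in\mathbb R$, and with the following properties.*

*i. (Shape.) There are continuous functions $\lambda>0$ and $\gamma$ on $[0,T]$ such that*
$$\|\lambda(t)e^{-i\gamma(t)}A_*(\lambda(t)\,\cdot\,,t)-Q\|_{H^2}<\delta .$$

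*ii. (Rest and explosion.) The width satisfies $|\lambda-1|<\delta$ outside an interval of length $\delta T$, and $\max\lambda>R$.*

*iii. (Stability.) There are $c,C>0$ such that every solution with $D=\|A(0)-A_*(0)\|_{H^2}$ small enough is global and satisfies*
$$\|A(t)-e^{i\phi}A_*(\cdot-\mathbf x_0,t+t_0)\|_{H^2}\le CDe^{-ct},\qquad t\ge0,$$
*for some shifts with $|\phi|+|\mathbf x_0|+|t_0|\le CD$.*

The open set is a neighborhood of the second line of Table I. Rescaling $\mathbf x$ turns $c_1=1$ into $c_1=0.5$.

| | $\epsilon$ | $b_1$ | $c_1$ | $b_3$ | $c_3$ | $b_5$ | $c_5$ |
|---|---|---|---|---|---|---|---|
| exploding soliton of [5] | −0.1 | 0.125 | 0.5 | −1 | 1 | 0.1 | −0.6 |
| Theorem | $-a\eta^3$ | $\eta^3$ | 1 | $-g\eta^3$ | 1 | $h\eta^3$ | $-\nu\eta^2$ |

*Table I. Parameters of exploding solitons.*

With $M=\int Q^2$, $M_2=\int r^2Q^2$ and $I=\int Q^6$, the constants are
$$\nu=\frac{3M_2}{8I},\quad a=k\theta,\quad 2g-1=k(1+\theta),\quad h=\frac{kM}{I},\quad k=\frac{\kappa M_2}{8M}. \tag{2.3}$$
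We will choose $\theta>0$ small, then $\kappa>0$, and finally $\eta>0$ small. The equation reads
$$\partial_tA=i(\Delta A+|A|^2A-\eta^2\nu|A|^4A)+\eta^3F(A),\qquad F(A)=-aA+\Delta A+g|A|^2A-h|A|^4A. \tag{2.4}$$

## III. Modulation method

### A. The ground state

Let $(\cdot,\cdot)$ be the real $L^2$ product. Put $\Lambda=1+\mathbf x\cdot\nabla$, $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. Then
$$\int|\nabla Q|^2=M,\quad \int Q^4=2M,\quad(\Lambda Q,Q)=0,\quad(\Lambda Q,r^2Q)=-M_2,$$
$$L_-Q=0,\quad L_-(r^2Q)=-4\Lambda Q,\quad L_+Q=-2Q^3,\quad L_+\Lambda Q=-2Q .$$
The linearized Schrödinger operator is $\mathcal L(u_1+iu_2)=L_-u_2-iL_+u_1$. Equivalently, $\mathcal L=i(\Delta-1)+V_0$ with $V_0u=iQ^2(2u+\bar u)$.

The following facts are standard [14, 15]. We have $L_+\ge0$ on $Q^\perp$, and $L_+$ is invertible on radial Schwartz functions. The function $\rho=L_+^{-1}(r^2Q)$ satisfies $(\rho,Q)=M_2/2$. The generalized kernel of $\mathcal L$ is
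$$\mathcal G=\operatorname{span}_{\mathbb R}\{iQ,\ \Lambda Q,\ ir^2Q,\ \rho,\ \partial_jQ,\ ix_jQ\}.$$
The symplectic form $\operatorname{Im}\int\bar uv$ is nondegenerate on $\mathcal G$, and the symplectic projection $\Pi$ onto $\mathcal G$ commutes with $\mathcal L$. On $\ker\Pi$, the form $(L_+u_1,u_1)+(L_-u_2,u_2)$ is coercive in $H^1$, and $\mathcal L$ is invertible on Schwartz functions.

We also use the Spectral Property of Merle and Raphaël [16]. It was established in two dimensions, with numerical assistance, by Fibich, Merle and Raphaël [17] (see also [18]).

**Spectral Property.** *If $u=u_1+iu_2\in H^1(\mathbb R^2)$ satisfies $u_1\perp Q,\Lambda Q,x_jQ$ and $u_2\perp\Lambda Q,\Lambda^2Q,\partial_jQ$, then*
$$H(u):=\int|\nabla u|^2+rQQ'(3u_1^2+u_2^2)\ \ge\ c\int|\nabla u|^2+e^{-r}|u|^2$$
*with a universal constant $c>0$.*

### B. Spatial profile and slow equations

Put $Su=e^{i\gamma}\lambda^{-1}u(\cdot/\lambda)$, $w=\lambda^{-2}$, $q=(\lambda,v,m)$ and $\tau=\eta t$. We seek an approximate solution $\tilde A=SP(\cdot\,;q)$, where
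$$\frac{d\gamma}{dt}=w,\qquad \frac{dq}{d\tau}=X_\eta(q)=\Big(v,\ \frac{w-m}{\lambda^3},\ \sum_{j\ge0}\eta^{2j}G_j(q)\Big).$$
Substitution in (2.4) gives
$$\eta\lambda^2X_\eta\!\cdot\!\nabla_qP-\eta\lambda v\Lambda P=i(\Delta P-P+|P|^2P-\eta^2\nu w|P|^4P)+\eta^3(-a\lambda^2P+\Delta P+g|P|^2P-hw|P|^4P).$$
This is invariant under $(\eta,P)\mapsto(-\eta,\bar P)$, so we take $P=Q+\sum\eta^nP_n$ with $P_n$ real for even $n$ and imaginary for odd $n$. Through order two it is solved by
$$P=e^{i\eta\lambda vr^2/4}(Q+\eta^2R_2)+O(\eta^3),\qquad L_+R_2=\tfrac14(m-w)r^2Q-\nu wQ^5 .$$
By the choice of $\nu$, $(R_2,Q)=-\frac12(L_+R_2,\Lambda Q)=mM_2/8$.

At each even order we invert $L_+$. At order $2j+3$ we invert $L_-$, which requires a right side orthogonal to $Q$. The function $G_j$ first appears at this order, in the term $\lambda^2G_j\partial_mP_2=\lambda^2G_j\rho/4$. Since $(\rho,Q)\ne0$, the orthogonality condition determines $G_j$.

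Truncating the series, we obtain for any $N$ a function $\tilde A$ that solves (2.4) with error $O(\eta^N)$. This bound holds in the Schwartz class, together with derivatives in $(q,\gamma)$, for $q$ in compact subsets of $\{\lambda>0\}$. We call a quantity *moderate* if it is $O(\eta^{-C})$, and *negligible* if it is $O(\eta^{N-C})$, with an exponent $C$ independent of $N$. We fix $N$ large before choosing $\eta$.

The power is $\|\tilde A\|_2^2=M+\eta^2M_2m/4+O(\eta^3)$. The balance $\frac d{dt}\|A\|_2^2=2\eta^3(F(A),A)$ therefore gives
$$G_0=\frac8{M_2}\big(-aM+(2g-1)Mw-hIw^2\big)=-\kappa(w-\theta)(w-1). \tag{3.1}$$

### C. Contraction of volume

The field $X_0$ is divergence free, so attraction can come only from higher orders.

**Lemma 1.** *Consider periodic orbits of $X_\eta$ that lie in a fixed compact set and have bounded period. Their monodromy matrices $\mathsf M$ satisfy*
$$\log\det\mathsf M=\eta^2\oint d(w)\,d\tau+O(\eta^3),$$
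*where $d$ is a quadratic polynomial independent of $\eta$. If $\theta<1/2$, then $d(1)<0$.*

*Proof. Step 1: a trace formula.* Up to $O(\eta)$, the tangent vectors
$$\partial_\gamma\tilde A,\quad\partial_\lambda\tilde A,\quad\eta^{-1}\partial_v\tilde A,\quad\eta^{-2}\partial_m\tilde A \tag{3.2}$$
are the images under $S$ of $iQ$, $-\Lambda Q/\lambda$, $i\lambda r^2Q/4$ and $\rho/4$. A fundamental system of the variational equation for $(q,\gamma)$ gives four functions in their span that solve the linearization of (2.4) with negligible error.

Let $\Omega(t)$ be the matrix of symplectic products of these functions. Its inverse is moderate, and over one period $\det\Omega$ is multiplied by $(\det\mathsf M)^2$. The Hamiltonian part of (2.4) preserves symplectic products. Hence, up to a negligible error, $\frac d{dt}\log\det\Omega$ is $2\eta^3$ times the trace of $F'(\tilde A)$ followed by the symplectic projection onto the span of (3.2). Write this trace as $d(w)+O(\eta)$.

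Let $\chi\in2\rho/M_2+\mathbb R\Lambda Q$ be determined by $(\chi,r^2Q)=0$. Then $(\chi,Q)=1$, so the pairs $\{\chi,\Lambda Q\}$ and $\{Q,-r^2Q/M_2\}$ are biorthogonal. Adding the contributions of the real and imaginary parts gives
$$d(w)=\mathcal T(-2a+2w\Delta+4gwQ^2-6hw^2Q^4),\qquad \mathcal T(B)=(B\chi,Q)-\frac{(B\Lambda Q,r^2Q)}{M_2}.$$
Put $\sigma=(\chi,Q^3)$. Since $(\Lambda Q,r^2Q^3)=0$, we find $\mathcal T(1)=2$, $\mathcal T(Q^2)=\sigma$ and $\mathcal T(L_-)=2$, whence $\mathcal T(\Delta)=-\sigma$. Thus
$$d(w)=-4a+2\sigma(2g-1)w-6hw^2\Big[(\chi,Q^5)-\frac1{3M_2}\int r^2Q^6\Big]. \tag{3.3}$$

*Step 2: $\sigma\ge3$.* Let $\chi_0=(Q+\Lambda Q)/M$ and $\chi_1=\chi-\chi_0$. Then $\chi_1\perp Q,r^2Q$, and $L_+\chi\in\operatorname{span}(Q,r^2Q)$. Therefore
$$0\le(L_+\chi_1,\chi_1)=-(L_+\chi_0,\chi_1)=\tfrac2M(Q^3,\chi_1)=\tfrac2M(\sigma-3).$$

*Step 3: with $p=-Q'/(rQ)>0$, the function $r^2+1/p$ is increasing.* The equation for $Q$ gives
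$$Z:=r^3Q^2(2rp^2-p')=r^2Q'^2-2rQQ'+r^2(Q^2-Q^4),\qquad Z'=2r^3pQ^2(3Q^2-2-p).$$
We must show $Z>0$. Otherwise, since $Z$ vanishes at $0$ and $\infty$, it has a nonpositive interior minimum. There $p'>0$, so $3Q^2-2-p$ vanishes with negative derivative. This gives $Z''<0$, which is impossible at a minimum.

*Step 4: the sublevel sets of $\chi/Q$ are intervals in $r$.* For radial $u$, the function $V=rQ^2(u/Q)'$ satisfies $V'=-rQL_-u$, and hence
$$\mathcal MV:=-\Big(\frac{V'}{rQ^4}\Big)'-\frac{2V}{rQ^2}=(Q^{-3}L_+u)'.$$
Take $u=\chi$, for which $L_+\chi=(2/M_2)(r^2-c_0)Q$ with a constant $c_0$. Then $\mathcal MV$ is a positive multiple of $r^2+1/p-c_0$. By Step 3 it changes sign at most once, from negative to positive. For large $r$ we have $V'<0$ and $V\to0$, so $V>0$ there.

Taking $u=-\Lambda Q$ gives $V_1=r^2(Q'^2-Q^2+Q^4)$, with $\mathcal MV_1=(2Q^{-2})'>0$. Also $V_1>0$, because $Q'^2-Q^2+Q^4/2$ decreases to zero. The Wronskian $W=(V'V_1-VV_1')/(rQ^4)$ satisfies
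$$W(0)=0,\qquad W'=V\mathcal MV_1-V_1\mathcal MV .$$

Suppose that a positive nodal interval of $V$ precedes a negative one. Both are bounded, and on one of them $\pm V>0$ and $\pm\mathcal MV\le0$. On that interval $\pm W$ increases strictly, yet it is nonnegative at the left end and nonpositive at the right end. This contradiction proves the claim.

*Step 5: the sign.* The function $\psi=\chi-\sigma Q/(2M)$ satisfies $(\psi,Q^3)=0$ and $(\psi,Q)=1-\sigma/2<0$. By Step 4, $\{\psi<0\}$ is an interval. Let $q_1,q_2\ge0$ be the values of $Q^2$ at its ends. Then
$$0\le\big(\psi,Q(Q^2-q_1)(Q^2-q_2)\big)\le(\psi,Q^5),$$
so $(\chi,Q^5)\ge\sigma I/(2M)$. Since $r^2$ increases and $Q^4$ decreases, Chebyshev's inequality gives $\int r^2Q^6\le M_2I/M$. By (2.3) and (3.3),
$$d(1)\le-k(\sigma-2)(1-2\theta)<0.\qquad\square$$

### D. Radiation

The width changes at rate $\eta$, whereas radiation is damped only at rate $\eta^3$. The next lemma shows that the change of width cannot pump the radiation. Its proof uses Kato smoothing and follows ideas of Beceanu [19], including the artificial damping of the zero modes. The use of the Spectral Property to exclude eigenvalues follows [20].

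**Lemma 2.** *Let $\zeta=(1+r^2)^{-1}$, and let $\lambda(t)$, $t\in\mathbb R$, stay in a fixed compact subset of $(0,\infty)$. Suppose that $b\ge0$ and the quantities $|\dot\lambda|$, $|\dot\gamma-w|$ and $\|\zeta^{-1}W(t)\zeta^{-1}\|_{L^2\to L^2}$ are uniformly small enough, where $W(t)$ is real-linear. Then solutions of*
$$\partial_tu=(i+b)\Delta u+wS(V_0-\Pi)S^{-1}u+W(t)u$$
*satisfy $\|u(t)\|_2\le C\|u(s)\|_2$ for all $t\ge s$, with a uniform constant $C$.*

*Proof. Step 1: a reference equation.* Solutions of $\partial_tu=((i+b)\Delta-\zeta^2)u+\zeta f$ obey
$$\|u(t)\|_2^2+\int_s^t\|\zeta u\|_2^2\le\|u(s)\|_2^2+\int_s^t\|f\|_2^2. \tag{3.4}$$
So the retarded map $\mathcal K:f\mapsto\zeta u$ is a contraction on $L^2(\mathbb R;L^2)$. Its Laplace symbol is
$$\hat{\mathcal K}(z)=1-(1+\mathsf R(z))^{-1},\qquad \mathsf R(z)=\zeta(z-(i+b)\Delta)^{-1}\zeta,\qquad\operatorname{Re}\mathsf R\ge0 .$$
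The free resolvent has kernel $K_0(\xi)/(2\pi(i+b))$, where $\xi=\sqrt{z/(i+b)}\,|\mathbf x-\mathbf x'|$. For $\operatorname{Re}\xi\ge0$ the Bessel function satisfies
$$|K_0(\xi)|\le C|\xi|^{-1/2},\qquad K_0(\xi)=-\log\xi+\text{const}+O(|\xi|^{1/2}).$$
Hence $\mathsf R$ is continuous in Hilbert–Schmidt norm for $b\in[0,1]$, $\operatorname{Re}z\ge0$, $z\ne0$, and it vanishes as $|z|\to\infty$.

As $z\to0$, $\mathsf R$ is the sum of a convergent operator and a diverging multiple of the projection on $\zeta$. By the Schur complement formula, $(1+\mathsf R)^{-1}$ tends to the inverse of the limiting compression of $1+\mathsf R$ to $\zeta^\perp$, extended by zero. Thus $\hat{\mathcal K}$ is compact, jointly norm continuous for $b\in[0,1]$ and $\operatorname{Re}z\ge0$, and zero at infinity.

The equation of the lemma is the reference equation with $f=B\zeta u$, where
$$B(t)=1+\zeta^{-1}\big(wS(V_0-\Pi)S^{-1}+W\big)\zeta^{-1}.$$
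By (3.4) it suffices to show that $1-\mathcal KB$ has a uniformly bounded causal inverse. Put $\mathcal K_\alpha=e^{-\alpha t}\mathcal Ke^{\alpha t}$. We prove, uniformly in $\alpha\ge0$, that
$$\|f\|\le C\|(1-\mathcal K_\alpha B)f\|\qquad\text{in }L^2(\mathbb R;L^2). \tag{3.5}$$
For large $\alpha$ we have $\|\mathcal K_\alpha B\|<1$. Given (3.5), finitely many Neumann series then carry the causal inverse down to $\alpha=0$.

*Step 2: frozen coefficients.* Let $b=0$, $W=0$, $\lambda$ be constant and $\dot\gamma=w$. After removing the phase and complexifying, $1-\mathcal K_\alpha B$ is a Fourier multiplier in $t$. Its symbol is the identity minus a compact operator, is continuous in $(z,\lambda)$, and tends to the identity at infinity. So (3.5) holds if the symbol is injective for $\operatorname{Re}z\ge0$.

After rescaling to $\lambda=1$, an element of the kernel gives a solution
$$u=e^{zt}U_1+\overline{e^{zt}U_2}\quad\text{of}\quad\partial_tu=(\mathcal L-\Pi)u .$$
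Each $U_j$ is a free resolvent, or a boundary value of one, applied to a source that is Schwartz by elliptic regularity. At a threshold $z=\pm i$, the limit in Step 1 makes the threshold component a constant plus the logarithmic potential of a source of mean zero. Since $\mathcal L-1$ has spectrum $\{-1\}$ on $\mathcal G$, we have $\Pi u=0$.

If $\operatorname{Re}z>0$, then $u$ is Schwartz, and conservation of the coercive energy forces $u=0$. If $z=i\mu$, then
$$(-\Delta+1+\mu)U_1=f_1:=Q^2(2U_1+U_2),\qquad(-\Delta+1-\mu)U_2=f_2:=Q^2(U_1+2U_2).$$
For $|\mu|<1$ both components are Schwartz. For $|\mu|>1$, note that $\int\bar f_1U_1+\bar f_2U_2$ is real. The Fourier transform of the source of the radiating component therefore vanishes on the resonant circle, and both components are again Schwartz. So in every case, thresholds included,
$$\nabla^j(u-c(t))=O(r^{-1-j})\qquad(j\ge0) \tag{3.6}$$
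for some function $c(t)$.

Add to $u$ time-dependent real multiples of $\Lambda Q$ and $iQ$ to obtain $\tilde u=\tilde u_1+i\tilde u_2$ with $\tilde u_1\perp\Lambda Q$ and $\tilde u_2\perp\Lambda^2Q$. Since $\Pi u=0$, all the orthogonality conditions of the Spectral Property hold. Also $\partial_t\tilde u-\mathcal L\tilde u\in\operatorname{span}(\Lambda Q,iQ)$, and these extra terms drop out of the virial identity
$$\frac d{dt}(\tilde u_1,\Lambda\tilde u_2)=H(\tilde u).$$
As $\tilde u$ is periodic in time, $H(\tilde u)$ has mean zero.

To justify this when $c(t)\neq0$, replace $\Lambda$ by $\nabla\varphi_\ell\cdot\nabla+\frac12\Delta\varphi_\ell$. Here $\varphi_\ell=\ell^2\varphi(\cdot/\ell)$, and $\varphi\in C_c^\infty$ equals $r^2/2$ near $0$. The additional term $\int\Delta^2\varphi_\ell|\tilde u|^2$ is $O(1/\ell)$, by (3.6) and $\int\Delta^2\varphi_\ell=0$. The other terms converge as $\ell\to\infty$.

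The Spectral Property extends to functions satisfying (3.6) by logarithmic cutoffs. Hence $\tilde u=0$, and $u\in\mathcal G\cap\ker\Pi=\{0\}$. Applying this also to $(iU_1,iU_2)$ gives $U_1=U_2=0$.

*Step 3: slow coefficients.* By norm continuity, Step 2 remains valid for small $b$. Take compactly supported smooth functions $\phi_j=\phi(t/\ell-j)$ with $\sum\phi_j^2=1$. Then
$$\sum_j\|[\mathcal K_\alpha,\phi_j]f\|^2=o(1)\|f\|^2\qquad(\ell\to\infty).$$
This is immediate for convolutions with continuous, compactly supported kernels. By Step 1, such convolutions approximate $\mathcal K_\alpha$ in norm, uniformly in $\alpha$ and $b$.

Fix $\ell$ large. Under the hypotheses, $B$ is as close as we wish to a frozen operator on the support of each $\phi_j$. Applying Step 2 to each $\phi_jf$ and summing the squares gives (3.5). $\square$

## IV. Exploding solitons

We study $X_0$ in the reversed time $s=-\tau$, with primes denoting $d/ds$. By (3.1),
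$$\lambda''=(w-m)\lambda^{-3},\qquad m'=\kappa(w-\theta)(w-1). \tag{4.1}$$
With $y=\lambda^2$ and $E=\frac12\lambda'^2-\frac12mw+\frac14w^2$, direct computation gives
$$E'=-\tfrac12wm',\quad y''=4E+w^2,\quad y'^2=8Ey+4m-2w,\quad(\log w)''=4Ew+4mw^2-3w^3. \tag{4.2}$$
It follows that
$$y^3y'''+2y'=2\kappa(y-1)(1-\theta y).$$

The rest state is the equilibrium $O$ with $\lambda=m=1$. Its characteristic equation is $\xi^3+2\xi=2\kappa(1-\theta)$. The roots are $2\alpha>0$ and $-\alpha\pm i\omega$, where $\omega^2=2+3\alpha^2$. Let $\mathcal W$ be the unstable orbit that leaves $O$ with $y$ increasing. We show that $\mathcal W$ can make a large excursion and return to $O$.

### A. The large excursion

**Lemma 3.** *For small $\theta$ there is a compact interval $J$ of values $\kappa\asymp\theta^{3/2}$ for which $\mathcal W$ passes beyond $y=1/\theta$ and returns to this level transversally. The return point is continuous in $\kappa$ and satisfies $-\frac32\theta\le E<0$ and $0.85\le m\le3$. The values $m=0.85$ and $m=3$ are attained at the two ends of $J$.*

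*Proof.* Put $\beta=\theta/(1-\theta)$ and $x=\beta(y-1)$, and let dots refer to the time $\kappa(1-\theta)s$. The equation becomes
$$K(x+\beta)^3\dddot x+\dot x=f(x):=x(1-x),\qquad K=\frac{\kappa^2(1-\theta)^2}{2\beta^3}.$$
Write $p=\dot x$ and $e=\ddot x$. Both are positive at the start of $\mathcal W$. While $p>0$,
$$K\frac{de}{dx}=\frac{f/p-1}{(x+\beta)^3}. \tag{4.3}$$
Over the same range, the function
$$Z=\frac{(f-p)^2}{2K(x+\beta)^3}+\frac{e^2}2-(1-2x)ep$$
satisfies $\dot Z\le2p^2e-(1-2x)e^2$. Integrating from $O$ gives
$$Z\le\tfrac23p^3-\int_0^x(1-2x)\frac{e^2}{p}\,dx. \tag{4.4}$$
Since $e^2/p=\frac49\big(d(p^{3/2})/dx\big)^2$, the Cauchy–Schwarz inequality gives, for $x<1/2$,
$$Z\le p^3\Big(\frac23-\frac{8}{9\,|\log(1-2x)|}\Big). \tag{4.5}$$
This is negative for $x\le1/3$, whereas $Z\ge0$ at a zero of $e$. So $e>0$ up to $x=1/3$.

*(a) If $e\ge0$ up to $x=4$, then $0<e<2$ for $x<4$, and $K>1/5$.*

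A zero of $e$ at $x_1<4$ would be double. Then $p=f(x_1)$ there, so $1/3<x_1<1$, and afterwards $p\ge f(x_1)$. Beyond $x_1$, the quantity $f/p-1$ is therefore at most $1/8$ on $[1/3,2/3]$, at most $0$ on $[2/3,1]$, and at most $-1$ on $[1,4]$. By (4.3),
$$Ke|_{x=4}\le\tfrac{27}{64}-\tfrac{15}{32}+O(\beta)<0,$$
a contradiction.

At the maximum of $e$ we have $x<1$ and $p=f\le1/4$. There (4.4) gives $e^2/2\le2ep+\frac23p^3$, so $e<2$. Finally, (4.3) gives $2K>Ke|_{x=1}\ge\frac{15}{32}-O(\beta)$.

*(b) For some $K=K_1>1$ independent of small $\theta$, $e$ stays positive forever.*

Let $p_0,e_0$ be the values at $x=1/4$. By (4.5), $-e_0p_0/2\le Z\le-p_0^3/2$, so $e_0\ge p_0^2$ and $Ke_0^{3/2}\ge Kp_0^3$. If $p_0<1/16$, then $f/p-1\ge x/(2p_0)$ on $[4p_0,1/4]$, and (4.3) also gives
$$Ke_0^{3/2}\ge Ke_0p_0\ge\frac12\int_{4p_0}^{1/4}\frac{x\,dx}{(x+\beta)^3}.$$
These two bounds show that $Ke_0^{3/2}\to\infty$, and hence $Ke_0\to\infty$, as $K\to\infty$ and $\beta\to0$. As long as $e\ge e_0/2$, we have $p^2\ge e_0(x-1/4)$, and (4.3) gives
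$$K(e_0-e)\le8+3e_0^{-1/2}<Ke_0/2 .$$
This proves (b).

Let $K_+$ be the least $K\in[1/5,K_1]$ for which $e\ge0$ forever. By (a) and (4.3), $e>0$ forever at $K_+$. Decrease $K$ from $K_+$ to the first value $K_-$ at which $e$ vanishes somewhere in $x\le4$. By (a), $K_->1/5$ and this zero is at $x=4$.

*(c) For $K\in[K_-,K_+)$ the orbit returns to $y=1/\theta$.*

The first zero of $e$ lies in $x\ge4$. Afterwards $e$ decreases while $p\ge0$, so $y$ reaches a strict maximum. Consider
$$\Psi=\tfrac12\lambda'^2+\tfrac14(\theta-w)(2m-\theta-w),\qquad\Psi'=\tfrac\kappa2(w-\theta)^2(1-w).$$
It is positive when the orbit enters $w\le\theta$, and nondecreasing in that region. So any critical point of $y$ there has $w<\theta$ and $m>w$, and is a strict maximum. Thus $y$ descends monotonically and cannot meet $y=1/\theta$ tangentially.

If $y$ converged to a limit $\ge1/\theta$, monotonicity of $m$ and (4.1) would give $m-w\to0$ and $\lambda'\to0$. Then $\lim\Psi\le0$, which is false. So the return occurs and is transversal, and the return point is continuous in $K$.

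By (4.2), $E<0$ at the maximum and $E$ decreases during the descent. At the return point, $y'^2\ge0$ gives $E\ge-m\theta/2$.

*(d) The value of $m$ at the return point.*

As $K\uparrow K_+$, the time spent in $w\le\theta/2$ tends to infinity, and so does this value.

Now let $K=K_-$. At $x=4$ we have $e=0$ and $p\le4$. From there to the maximum, $-C\le\dot e\le-c/x$ uniformly in $\theta$, so $x$ and $e$ remain bounded. At the maximum, therefore, $y=O(1/\theta)$ and $m=w-yy''/2=O(\theta)$. If $m$ reaches $2\theta$ during the descent, then from that moment $\lambda''\le-c\theta^{5/2}$, and the remaining time is $O(\theta^{-3/2})$. Since $m'\le\kappa\theta$, the return value is $O(\theta)$.

The intermediate value theorem now gives $J$. $\square$

### B. Return to the rest state

**Lemma 4.** *For small $\theta$ there is $\kappa_0\in J$ for which $\mathcal W$ is homoclinic to $O$. The loop is split for some $\kappa$ arbitrarily close to $\kappa_0$.*

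*Proof.* We choose a large $Y$, then small $E_0\le1/Y$ and $\varepsilon$, and then $\theta$. The estimates of Step 1 hold while $0.8\le m\le4$ and $|E|\le E_0$.

*Step 1: $E$ moves away from zero.* Call a stay in $y<Y$ a *passage*, and a stay in $y>Y$ a *flight*. On a complete orbit with $\kappa=E=0$, (4.2) gives
$$\int(w^3-w^2)\,ds=4\sqrt m\,\big(\tfrac43m-1\big)>0.23 .$$
By continuous dependence, each passage has bounded duration and lowers $E$ by an amount between $\kappa/10$ and $C\kappa$. It changes $m$ by $O(\kappa)$.

During a flight, $\lambda''\le-\frac12\lambda^{-3}$ and $\lambda'^2\le6/Y$. Hence $\int\lambda^{-3}ds\le10Y^{-1/2}$ and $\int w^2ds\le10/Y$. Moreover,
$$-\tfrac\kappa2\theta w\le E'\le\tfrac\kappa2w^2,\qquad|m'|\le\kappa(w+\theta).$$
For $Y\ge200$, a flight therefore raises $E$ by at most $\kappa/40$.

Start at the return point of Lemma 3. On the flight after the $j$-th passage, $E\le-j\kappa/20$, so $y\le40/(j\kappa)$ by (4.2). The bound on $\lambda''$ then shows that this flight lasts at most $C/(j\kappa)$ and has $\int w\,ds\le C(j\kappa)^{-1/2}$. In particular, it lowers $E$ by at most $o(\kappa)$. The initial descent from $y=1/\theta$ obeys these bounds on duration and on $\int w\,ds$ with $j=1$.

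Let $n=\lceil\varepsilon\theta^{-3/2}\rceil$, so that $n\kappa\asymp\varepsilon$. Up to the end of the $n$-th passage, $|E|\le C\varepsilon$, and $m$ changes by at most
$$C\big(\varepsilon+\sqrt\varepsilon+\theta\log n\big)<0.01 .$$
This keeps the orbit in the range assumed above. The state at the end of the $n$-th passage is continuous in $\kappa$ and has $E\le-2c\varepsilon$. The same estimates show that $E$ can rise only by $O(\kappa)$ over any time interval on which $|E|\le E_0$. So afterwards $E\le-c\varepsilon$ for as long as $0.8\le m\le4$.

*Step 2: shooting.* On the compact set $\mathcal C=\{0.8\le m\le4,\ E\le-c\varepsilon\}$ we have $w\ge c\varepsilon/2>\theta$. There $\Phi=E+m/2$ satisfies
$$\Phi'=-\tfrac\kappa2(w-\theta)(w-1)^2\le0 .$$
Define $\tilde m=m-\kappa y'/2$ and $\tilde E=\Phi-\tilde m/2$. They differ from $m$ and $E$ by $O(\kappa)$, and
$$\tilde m'/\kappa=(m-1)w-\lambda'^2+O(\theta)=\tfrac12(w-1)^2-\tfrac12-2E+O(\theta).$$
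Within $\mathcal C$, therefore, $\tilde m'<0$ on $\mathcal E_-=\{\tilde m\le0.9\}$, and $\tilde E'<0$ on $\mathcal E_+=\{\tilde E\le-1/3\}$. These sets are disjoint because $E\ge-m^2/4$. Until it reaches one of them, the orbit stays in $\mathcal C$, since $m=2\Phi-2E<3.7$.

Let $J_\pm$ be the set of $\kappa\in J$ whose orbit, continued from the end of Step 1, reaches $\mathcal E_\pm$ first. The sets $J_\pm$ are disjoint and relatively open. The end of $J$ with $m=0.85$ lies in $J_-$.

The other end does not. To see this, put $\xi=2\sqrt{-E}$, and let $\langle\cdot\rangle$ be the average over a time interval of length $\kappa^{-1/2}$ spent in $\mathcal C$. Up to $o(1)$ as $\theta\to0$, (4.2) gives
$$\langle w^2\rangle=\xi^2,\qquad\langle w\rangle\le\xi,\qquad\langle w^3\rangle=\tfrac13\xi^2\big(4m-\langle w\rangle\big).$$
Consequently
$$\langle(m+\xi)'\rangle/\kappa\ \ge\ \xi\big(\tfrac43m-2+\tfrac23\xi\big)-o(1),$$
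which is positive when $m\ge3/2$. At this end of $J$, $m+\xi\ge2.99$ initially, and $\xi<1.16$ outside $\mathcal E_+$. So $m>1.8$ until the orbit reaches $\mathcal E_+$, if it ever does.

Thus $J_-$ has a relative boundary point $\kappa_0$, which lies in neither $J_-$ nor $J_+$. Its orbit stays in $\mathcal C$ forever. By LaSalle's principle it tends to the only invariant subset of $\{w=1\}$, which is $O$.

From the end of Step 1 onward, this orbit keeps a positive distance from $\mathcal E_\pm$. If the loop persisted for all nearby $\kappa$, the nearby orbits would do the same, contradicting $\kappa_0\in\overline{J_-}$. $\square$

### C. Periodic explosions

Elliptic orbits near conservative saddle-focus loops were studied by Biragov and Shilnikov [21]. We need a version that does not assume transversal splitting.

**Lemma 5.** *There are parameters $\kappa_n\to\kappa_0$ with periodic orbits of $X_0$ that go once around the loop, converge to it, and have multipliers $1,\pm i$.*

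*Proof.* We use Shilnikov's local expansion [22]. There are smooth coordinates $(u,z)\in\mathbb C\times\mathbb R$ near $O$, depending continuously on $\kappa$, with stable manifold $z=0$ and unstable manifold $u=0$. In these coordinates, the orbit that starts with $u=u_0$ and reaches a fixed level $z=z_1>0$ after time $s$ satisfies
$$u(s)=e^{(-\alpha+i\omega)s}u_0+o(e^{-\alpha s}),\qquad z(0)=e^{-2\alpha s}z_1+o(e^{-2\alpha s}).$$
The remainder estimates are uniform as $s\to\infty$, and hold also for first derivatives in $(u_0,s)$.

Take a small section $\operatorname{Im}u=0$ around a point $(u_*,0)$ of the loop with $u_*>0$. The flow along the loop maps $\{z=z_1\}$ to this section by
$$u\mapsto\big(u_*(\kappa)+O(u),\ \mu(\kappa)+\operatorname{Re}(\mathsf c(\kappa)u)+O(|u|^2)\big),$$
where $\mathsf c\ne0$ because the map is a diffeomorphism. By Lemma 4, $\mu(\kappa_0)=0$, and $\mu(\kappa')\ne0$ for some $\kappa'$ as close to $\kappa_0$ as we wish.

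For large $s$, the first fixed point equation has a solution $u_0=u_*(\kappa)+o(1)$, continuous in $(\kappa,s)$. With $\vartheta=\omega s+\arg\mathsf c$, the second equation is
$$\mu(\kappa)+e^{-\alpha s}|\mathsf c|u_*\big(\cos\vartheta+o(1)\big)=0. \tag{4.6}$$
The trace of the derivative of the return map is
$$\frac{|\mathsf c|u_*e^{\alpha s}}{2\alpha z_1}\big(\alpha\cos\vartheta+\omega\sin\vartheta+o(1)\big). \tag{4.7}$$

Let $\kappa$ range between $\kappa_0$ and $\kappa'$, and let $|\vartheta-\pi n|\le\pi/4$, where $n$ is large and $(-1)^n\mu(\kappa')<0$. The left side of (4.6) has opposite signs on the sides $\kappa=\kappa_0$ and $\kappa=\kappa'$ of this rectangle. Since $\omega>\alpha$, (4.7) has opposite signs on the other two sides. By the Poincaré–Miranda theorem they have a common zero.

The resulting fixed point has trace $0$. Its determinant is $1$ because $X_0$ is divergence free, so its eigenvalues are $\pm i$. $\square$

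### D. The exact solution and its stability

*Proof of the Theorem.* Fix $\theta<\min(1/2,R^{-2})$ small enough for Lemmas 3 and 4. The orbits of Lemma 5 have $\max\lambda>R$. Their periods tend to infinity, while their parts outside any given neighborhood of $O$ fit in one time interval of bounded length. Since $d(1)<0$, we can fix one that has property ii with $\delta/2$ in place of $\delta$, and for which $\oint d(w)\,d\tau<0$.

For small $\eta$ this orbit continues to a periodic orbit of $X_\eta$. Its nontrivial multipliers are complex conjugate, so by Lemma 1 both have modulus at most $e^{-c\eta^2}$. The corresponding approximate solution satisfies $\tilde A(t+\tilde T)=e^{i\tilde\Gamma}\tilde A(t)$ with $\tilde T\asymp1/\eta$. Let $\mathcal A(t)$ be the linearization of (2.4) at $\tilde A$, and put $\mathcal D=\partial_t-\mathcal A$.

*Step 1: drift.* We have
$$\mathcal D\partial_j\tilde A=O(\eta^N),\qquad\mathcal D(ix_j\tilde A)=2\partial_j\tilde A-2i\eta^3\partial_j\tilde A+O(\eta^N).$$
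For a Schwartz profile $Z(\cdot\,;q)$, $\mathcal D(SZ)=-wS\mathcal LZ+O(\eta)$. We can therefore correct $ix_j\tilde A$ order by order, starting at $\eta^3$, using profiles of the form $x_j$ times a radial function. At each order, the part of the error in $\ker\Pi$ is removed by inverting $\mathcal L$. The part in $\operatorname{span}(\partial_jQ,ix_jQ)$ is absorbed into two real coefficients $k_1(q),k_2(q)$. This gives $Y_j=ix_j\tilde A+O(\eta^3)$ with
$$\mathcal DY_j=k_1\partial_j\tilde A+k_2Y_j+O(\eta^N),\qquad k_1=2+O(\eta^3),\qquad k_2=2\eta^3w+O(\eta^4).$$
The value of $k_2$ follows from $\Pi(i\partial_jQ)=-ix_jQ$. Thus $\xi\,\partial_j\tilde A+pY_j$ is an approximate solution when $\dot p=-k_2p$ and $\dot\xi=-k_1p$. Since $k_2>0$, drift is damped.

*Step 2: linear stability.* Let $\mathcal V(t)$ be spanned by the vectors (3.2), the $\partial_j\tilde A$ and the $Y_j$. This space is $O(\eta)$-close to $S\mathcal G$, so it is a complement of $\ker\Pi(t)$, where $\Pi(t)=S\Pi S^{-1}$. Add to $\mathcal A$ a negligible operator of finite rank, vanishing on $\ker\Pi(t)$, that makes the approximate solutions in $\mathcal V(t)$ exact.

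Decompose a solution of the modified equation as $u=u_0+\psi$, with $u_0\in\mathcal V(t)$ and $\Pi(t)\psi=0$. Differentiating the constraint gives
$$\partial_t\psi=\mathcal A\psi-\Theta\psi,$$
where $\Theta\psi\in\mathcal V(t)$ is determined by $\Pi(t)\Theta\psi=(\dot\Pi(t)+\Pi(t)\mathcal A)\psi$. The leading term of this expression is $wS\Pi\mathcal LS^{-1}\psi=0$. Hence $\Theta$ is given by a Schwartz kernel of size $O(\eta)$.

Since $\Pi(t)\psi=0$, the function $e^{a\eta^3t}\psi$ solves an equation of the form in Lemma 2, with $b=\eta^3$ and $W=O(\eta)$. Therefore
$$\|\psi(t)\|_2\le Ce^{-a\eta^3(t-s)}\|\psi(s)\|_2 .$$

The component $u_0$ obeys the variational equation of the periodic orbit and the system of Step 1, forced by $\Theta\psi$. These systems decay at rate $c\eta^3$, with moderate constants, modulo the symmetry directions
$$\mathcal N(t)=\operatorname{span}\{i\tilde A,\ \partial_t\tilde A,\ \partial_1\tilde A,\ \partial_2\tilde A\}.$$
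Parabolic smoothing over one time unit passes from $L^2$ to $H^2$ at moderate cost. So, for $t\ge s$,
$$\|u(t)\|_{H^2}\le\eta^{-C}\|u(s)\|_{H^2},\qquad\operatorname{dist}_{H^2}\big(u(t),\mathcal N(t)\big)\le\eta^{-C}e^{-c\eta^3(t-s)}\|u(s)\|_{H^2}. \tag{4.8}$$

*Step 3: the return map.* Place $t=0$ at a point where $v$ is bounded away from zero. The Gram matrix of the four vectors spanning $\mathcal N(0)$ then has a moderate inverse. Let $\Sigma\subset H^2$ be their $L^2$-orthogonal complement. For small $u\in H^2$, solve (2.4) with $A(0)=\tilde A(0)+u$, and set
$$\mathcal P(u)=e^{-i(\tilde\Gamma+\phi)}A(\cdot+\mathbf x_0,\tilde T+t_0)-\tilde A(0),$$
with the small shifts $(\phi,\mathbf x_0,t_0)$ chosen so that $\mathcal P(u)\in\Sigma$.

The space $H^2$ is an algebra and the nonlinearity is polynomial. By Duhamel's formula and (4.8), the solution exists on $[0,2\tilde T]$ for $\|u\|_{H^2}\le\eta^C$, with moderate first and second derivatives in $u$. For $u=0$ it is negligibly close to $\tilde A$. Smoothing gives the same bounds for its space and time derivatives near $t=\tilde T$.

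By the implicit function theorem, $\mathcal P$ is defined on a ball of radius $\eta^C$ and has moderate second derivative there, with $C$ independent of $N$. Both $\mathcal P(0)$ and $D\mathcal P(0)|_\Sigma-\mathsf L$ are negligible, where $\mathsf L$ is the period map of the modified linear equation on $H^2/\mathcal N(0)\cong\Sigma$.

By (4.8), for small $c>0$ the norm
$$\|u\|_*=\sup_{n\ge0}e^{c\eta^2n}\|\mathsf L^nu\|_{H^2}$$
is equivalent to the $H^2$ norm on $\Sigma$ with moderate constants, and $\|\mathsf L\|_*\le e^{-c\eta^2}$. For $N$ large and $\eta$ small, $\mathcal P$ is therefore a contraction of the ball $\|u\|_*\le\eta^{N/2}$ into itself.

Since $\mathcal P$ preserves radial functions, its fixed point is radial and has $\mathbf x_0=0$. This fixed point defines $A_*$, which is negligibly close to $\tilde A$ over one period. Properties i and ii follow after a shift of the time origin.

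Any nearby initial value enters the ball after one application of $\mathcal P$, and its iterates converge geometrically. The successive shifts converge geometrically to those of the fixed point, so their deviations are summable, with sum $O(D)$. This gives iii.

Finally, fix $\eta$. Since $b_1>0$, the map $\mathcal P$ depends continuously in $C^1$ on all seven parameters [23]. The contraction, and with it i–iii, persists in a neighborhood of the parameters in Table I. $\square$

## V. Conclusion

The 2D CCQGLE has exponentially stable exploding solitons on open sets of parameters with the same signs as those simulated in [5]. The explosions can be arbitrarily large and arbitrarily rare. They follow a Shilnikov loop of the slow equations, in line with the picture proposed in [4]. The only numerically assisted input is the published Spectral Property [17].

The solutions constructed here are radial and periodic, and they lie near the Schrödinger limit. Their width and peak intensity change by arbitrarily large factors while their power changes little. The theorem does not cover the particular parameter values of [5], where the power also bursts, or the irregular and asymmetric explosions of [5, 7].

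## References

1. I. S. Aranson and L. Kramer, Rev. Mod. Phys. **74**, 99 (2002).
2. J. M. Soto-Crespo, N. Akhmediev and A. Ankiewicz, Phys. Rev. Lett. **85**, 2937 (2000).
3. S. T. Cundiff, J. M. Soto-Crespo and N. Akhmediev, Phys. Rev. Lett. **88**, 073903 (2002).
4. N. Akhmediev and J. M. Soto-Crespo, Phys. Lett. A **317**, 287 (2003).
5. F. Bérard and S. C. Mancas, arXiv:1302.1831.
6. F. Bérard, C.-J. Vandamme and S. C. Mancas, arXiv:1301.2997.
7. J. Cisternas, O. Descalzi, T. Albers and G. Radons, Phys. Rev. Lett. **116**, 203901 (2016).
8. T. Kapitula and B. Sandstede, Physica D **124**, 58 (1998).
9. W.-J. Beyn and J. Lorenz, Dyn. Partial Differ. Equ. **5**, 349 (2008).
10. E. N. Tsoy and N. Akhmediev, Phys. Lett. A **343**, 417 (2005).
11. G. Fibich and G. Papanicolaou, SIAM J. Appl. Math. **60**, 183 (1999).
12. G. Fibich and D. Levy, Phys. Lett. A **249**, 286 (1998).
13. P. Raphaël and J. Szeftel, J. Amer. Math. Soc. **24**, 471 (2011).
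14. M. I. Weinstein, SIAM J. Math. Anal. **16**, 472 (1985).
15. M. K. Kwong, Arch. Rational Mech. Anal. **105**, 243 (1989).
16. F. Merle and P. Raphaël, Ann. of Math. **161**, 157 (2005).
17. G. Fibich, F. Merle and P. Raphaël, Physica D **220**, 1 (2006).
18. K. Yang, S. Roudenko and Y. Zhao, arXiv:1712.07647.
19. M. Beceanu, Duke Math. J. **159**, 417 (2011).
20. J. L. Marzuola and G. Simpson, Nonlinearity **24**, 389 (2011).
21. V. S. Biragov and L. P. Shilnikov, Selecta Math. Soviet. **11**, 333 (1992).
22. L. P. Shilnikov, A. L. Shilnikov, D. V. Turaev and L. O. Chua, *Methods of Qualitative Theory in Nonlinear Dynamics*, Parts I and II (World Scientific, 1998, 2001).
23. D. Henry, *Geometric Theory of Semilinear Parabolic Equations* (Springer, 1981).
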